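\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Short relations between zero-cycles]{Short relations between zero-cycles on very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a rationally trivial zero-cycle supported at $N$ points of a very general complex abelian variety of dimension $g$ has vanishing power sums in all degrees up to $g-\sqrt{6N}$. This is a near converse to a theorem of Bloch. It determines the rational equivalence classes of all effective zero-cycles of degree at most $g-\sqrt{12g}$, and shows that the least degree of a non-trivial equivalence is governed by the Prouhet--Tarry--Escott problem. We also prove that $([x]-[0])^{*k}$ vanishes only for torsion points $x$ once $g\ge k+\sqrt{2k}$, extending a recent theorem of Voisin from $k=2$ to all $k$. The main tool is Gao's Ax--Schanuel theorem for the universal abelian variety.
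\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a complex abelian variety $A$ of dimension $g\ge 2$ the Chow group $\CH_0(A)$ is infinite-dimensional in the sense of Mumford \cite{Mum}, and it is usually very hard to decide whether two given zero-cycles are rationally equivalent. The group law does supply some equivalences. Put $V=A(\bb C)\otimes\bb Q$, and attach to a zero-cycle $Z=\sum_j n_j[x_j]$ its \emph{power sums}
\begin{equation}
p_t(Z)=\sum_j n_jx_j^t\in\Sym^tV \qquad (t\ge 0).
\end{equation}
By a theorem of Bloch \cite{Blo}, if $p_0(Z),\dots,p_g(Z)$ all vanish then $Z=0$ in $\CH_0(A)_{\bb Q}$. These relations hold on every abelian variety. The problem we address is to find the relations which hold on a \emph{very general} one.

Bloch's relations cannot be the whole answer, since $A$ contains curves, and the fibres of a map from such a curve to $\bb P^1$ do not all have the same $p_2$ (see Section \ref{sec:examples}). However, we will see that they come close to accounting for all relations involving few points.

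\begin{theorem}\label{thm:intro_sums}
Let $A$ be a very general abelian variety of dimension $g$, and let $Z$ be a zero-cycle supported at $N$ points which vanishes in $\CH_0(A)_{\bb Q}$. Then $p_t(Z)=0$ for all $0\le t\le g-\sqrt{6N}$.
\end{theorem}

The points in the support of $Z$ are arbitrary; only $A$ is assumed to be general. For effective cycles of small degree we obtain a complete answer.

\begin{corollary}\label{cor:intro_orbits}
Let $A$ be very general of dimension $g$, and let $k\le g-\sqrt{12g}$. Two cycles $[x_1]+\dots+[x_k]$ and $[y_1]+\dots+[y_k]$ on $A$ are rationally equivalent if and only if $\sum x_i=\sum y_i$ and, after reordering, every $x_i-y_i$ is torsion.
\end{corollary}

Earlier results on this question are of two kinds.
\begin{enumerate}
\item The effective cycles equivalent to a given one of degree $k$ form a countable set if $g$ is large. This was shown by Pirola \cite{Pir} for $k=2$, by Alzati and Pirola \cite{AP} for $k=3$, by Voisin \cite{Voi18} for $g$ exponential in $k$, and by Martin \cite{Mar} for $g$ at least about $2k$. These results do not say what the countable set is.
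\item Voisin \cite[Corollary 3.20]{Voi26} recently identified the set for the cycle $2[0]$: if $g\ge4$ then its members are supported at torsion points.
\end{enumerate}

What happens beyond the range of Corollary \ref{cor:intro_orbits} depends on a classical diophantine problem. Let $\kappa(A)$ be the least $k$ for which there are two rationally equivalent effective cycles of degree $k$ on $A$ whose images in $V$ are different. Let $P(s)$ be the \emph{Prouhet--Tarry--Escott number}: the least $k$ for which there are two different multisets of $k$ integers having the same sums of $t$th powers for $1\le t\le s$. One has
\begin{equation}\label{eq:PTE}
s+1\le P(s)\le \tfrac12 s(s+1)+1,
\end{equation}
and the lower bound is conjectured to be the truth; see \cite[\S21.9]{HW} and \cite{BI}.

\begin{theorem}\label{thm:intro_PTE}
If $A$ is very general of dimension $g\ge4$ then
\[
P(\lfloor g/4\rfloor)\le\kappa(A)\le P(g).
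\]
\end{theorem}

Thus for every $\alpha$ the bound $\kappa(A)=O(g^\alpha)$ is equivalent to $P(s)=O(s^\alpha)$. If we count points instead of degrees the answer is unconditional: the shortest non-trivial relation has $g+O(\sqrt g)$ points (Corollary \ref{cor:support}).

Behind these statements lies one which applies to many more abelian varieties. We call $A$ \emph{Hodge generic} if its Mumford--Tate group is $\operatorname{GSp}_{2g}$. We write $m(A)$ for the least transcendence degree over $\bb Q$ of a field of definition of $A$, and set
\begin{equation}
\mu_s(A)=m(A)-gs+\binom s2\qquad(1\le s\le g).
\end{equation}
For very general $A$ we have $\mu_s(A)=\binom{g-s+1}{2}$.

\begin{theorem}\label{thm:intro_rank}
Let $A$ be Hodge generic, and let $Z$ be a zero-cycle which vanishes in $\CH_0(A)_{\bb Q}$ and is supported on a subgroup of rank $r$. If $1\le s\le g$ and $rs\le\mu_s(A)$ then $p_s(Z)=0$.
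\end{theorem}

Writing $*$ for the Pontryagin product, we deduce the following.

\begin{corollary}\label{cor:intro_torsion}
Let $A$ be very general of dimension $g\ge2$, and let $k\ge1$.
\begin{enumerate}
\item Suppose $k\le g$ and $k\le\binom{g-k+1}{2}$, as holds when $g\ge k+\sqrt{2k}$. Then $([x]-[0])^{*k}=0$ in $\CH_0(A)_{\bb Q}$ if and only if $x$ is torsion.
\item Suppose $k\le1+(g-1)(g-2)/4$. Then $[x_1]+\dots+[x_k]$ is rationally equivalent to $k[0]$ if and only if the $x_i$ are torsion points with sum zero.
\end{enumerate}
\end{corollary}

For $k=2$ both conditions read $g\ge4$, and we recover \cite[Corollaries 3.19 and 3.20]{Voi26}. We are not aware of a previous result of this type for any $k\ge3$. The bound in (1) is asymptotically sharp, because $([x]-[0])^{*k}=0$ for all $x$ when $g<k$.

\begin{remark}
We do not determine $\kappa(A)$ exactly, and we do not know whether the losses of order $\sqrt g$ above are necessary. Some loss is: the case $k=2$ of Corollary \ref{cor:intro_torsion}(1) fails for $g=3$, as we check in Section \ref{sec:examples}.
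\end{remark}

\subsection{Strategy of proof}

We begin with Theorem \ref{thm:intro_rank}. After spreading out, the cycle and the rational equivalence live in an algebraic family with $m(A)$ moduli. We restrict to an analytic submanifold of the base on which the first $s$ rows of the period matrix are constant. Over this submanifold the total space carries $s$ holomorphic $1$-forms, and by Mumford's argument the pullbacks of their product along the points of $Z$ sum to zero. The Ax--Schanuel theorem shows that the pullbacks of the $s$ forms along $r$ independent sections are linearly independent, and so the identity between forms becomes the identity $p_s(Z)=0$.

Applied directly to a cycle with $N$ points, this only reaches those $s$ with $Ns$ of order at most $g^2$. To prove Theorem \ref{thm:intro_sums} we argue by induction on $s$. The vanishing of the lower power sums forces the support into a coset of a subgroup of rank $O(N/s)$, which is small enough for Theorem \ref{thm:intro_rank} to give the next power sum.

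\subsubsection*{Attribution}
The use of holomorphic forms is due to Mumford \cite{Mum}, and the idea of deforming an abelian variety while keeping part of its Hodge structure fixed underlies \cite{Pir,AP,Voi18,Mar}. Functional transcendence was used to compute the rank of Betti maps by Andr\'e, Corvaja and Zannier \cite{ACZ} and by Gao \cite{GaoBetti}, and was applied to loci on which some periods are constant by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. Lemma \ref{lem:castelnuovo} is an elementary estimate in the style of Castelnuovo; finer results on point sets of this kind can be found in \cite{LU}.

\section{Background}

\subsection{Conventions}

We work over $\bb C$. An abelian variety $A$ of dimension $g$ is \emph{very general} if $m(A)=g(g+1)/2$. In any moduli space of polarised abelian varieties this excludes a countable union of proper subvarieties. Since special subvarieties are defined over $\overline{\bb Q}$, a very general $A$ is Hodge generic. Both $m(A)$ and Hodge genericity are invariant under isogeny.

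Zero-cycles have rational coefficients unless they are effective or we say otherwise. The \emph{rank} of a subgroup of $A(\bb C)$ is the dimension of its span in $V=A(\bb C)\otimes\bb Q$. We use the same letter for a point of $A$ and its image in $V$, and write $\overline Z$ for the image of a zero-cycle $Z$ in the group ring $\bb Q[V]$.

\subsection{Power sums}

Zero-cycles form the group ring $\bb Q[A(\bb C)]$ under the Pontryagin product. Let $J$ be its augmentation ideal. The map $Z\mapsto\sum_{t\le g}p_t(Z)/t!$ sends $[x]$ to the truncated exponential of $x$, and gives a ring isomorphism
\begin{equation}\label{eq:exp}
\bb Q[A(\bb C)]/J^{g+1}\longrightarrow\bigoplus_{t=0}^g\Sym^tV,
\end{equation}
whose inverse sends $x\in V$ to $\log[x]=\sum_{i=1}^g(-1)^{i-1}([x]-[0])^{*i}/i$.

\begin{theorem}[Bloch, Roitman]\label{thm:bloch}
If $Z=\sum n_j[x_j]$ satisfies $p_t(Z)=0$ for $0\le t\le g$ then $Z=0$ in $\CH_0(A)_{\bb Q}$. If moreover the $n_j$ are integers and $\sum n_jx_j=0$ in $A$, then $Z=0$ in $\CH_0(A)$.
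\end{theorem}

\begin{proof}
By \eqref{eq:exp} we have $Z\in J^{g+1}$, which maps to zero in $\CH_0(A)_{\bb Q}$ by \cite{Blo}. The second claim follows because the kernel of the Albanese map is torsion-free \cite{Roi}.
\end{proof}

In particular the class of $Z$ in $\CH_0(A)_{\bb Q}$ depends only on $\overline Z$. We also note that $p_0(Z),\dots,p_d(Z)$ all vanish if and only if $\sum n_jf(x_j)=0$ for every polynomial function $f\colon V\to\bb Q$ of degree at most $d$. This condition is invariant under translation of $Z$.

\subsection{Holomorphic forms}

We need Mumford's argument over an analytic base, so we include the proof.

\begin{lemma}\label{lem:mumford}
Let $\ca C\to Y$ be a smooth proper family of curves over a complex manifold, and $\varphi\colon\ca C\to Y\times\bb P^1$ a finite map over $Y$. Suppose that $\operatorname{div}\varphi=\sum e_i\sigma_i(Y)$ for disjoint sections $\sigma_i$. Then $\sum e_i\sigma_i^*\eta=0$ for every holomorphic $s$-form $\eta$ on $\ca C$.
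\end{lemma}

\begin{proof}
The trace of $\eta$ along $\varphi$ is a holomorphic $s$-form on $Y\times\bb P^1$, and is therefore pulled back from $Y$. So it has the same restriction to $Y\times\{0\}$ and to $Y\times\{\infty\}$.

Near a section $\sigma_i$ with $e_i>0$ choose a fibre coordinate $w$ with $\varphi=w^{e_i}$, and write $\eta=\alpha+\beta\wedge dw$, where $\alpha$ and $\beta$ do not involve $dw$. The local trace of $\beta\wedge dw$ is a holomorphic multiple of $d\varphi$, so restricts to zero on $Y\times\{0\}$, while that of $\alpha$ restricts to $e_i\sigma_i^*\eta$. The same computation applies at $\infty$, and the lemma follows.
\end{proof}

\subsection{The Ax--Schanuel theorem}\label{sec:AS}

Let $\ca A_g$ be the moduli space of principally polarised abelian varieties with symplectic level $3$ structure, and let $M\to\ca A_g$ be the $r$th fibre power of the universal abelian variety. It is uniformised by
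\begin{equation}
u\colon\ca D=\bb H_g\times\operatorname{Mat}_{g\times r}(\bb C)\longrightarrow M,
\end{equation}
where $u(\tau,z)$ is the abelian variety $\bb C^g/(\bb Z^g+\tau\bb Z^g)$ together with the $r$ points given by the columns of $z$. An irreducible closed subvariety $B\subseteq M$ is \emph{bi-algebraic} if an irreducible component of $u^{-1}(B)$ is a component of the intersection of $\ca D$ with an algebraic variety.

The following results of Gao are stated for the universal abelian variety. They apply to $M$ because $M$ is the restriction of the universal abelian variety of dimension $gr$ along $A\mapsto A^r$.

\begin{theorem}[{\cite[Theorem 1.1]{GaoAS}}]\label{thm:AS}
Let $X\subseteq M$ be an irreducible closed subvariety, and $L\subseteq\ca D$ the intersection of $\ca D$ with an affine subspace of codimension $e$. Let $U$ be an irreducible component of $L\cap u^{-1}(X)$ with $\dim U>\dim X-e$. Then $u(U)$ lies in a bi-algebraic subvariety different from $M$.
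\end{theorem}

\begin{theorem}[{\cite[Proposition 1.1]{GaoAPZ}, see also \cite{GaoAS}}]\label{thm:bialg}
The image in $\ca A_g$ of a bi-algebraic subvariety $B\subseteq M$ is weakly special. If this image is all of $\ca A_g$ then, after a finite base change, $B$ is the translate of an abelian subscheme by a torsion section.
\end{theorem}

\begin{lemma}\label{lem:vertical}
Let $(A,\gamma_1,\dots,\gamma_r)$ be a point of $M$ with $A$ Hodge generic and the $\gamma_l$ linearly independent in $V$. Then every bi-algebraic subvariety $B\ne M$ through this point lies in a fibre of $M\to\ca A_g$.
\end{lemma}

\begin{proof}
A weakly special subvariety of $\ca A_g$ is obtained from a special subvariety by splitting its adjoint Shimura datum as a product and fixing a point of one factor \cite[Theorem 4.3]{Moo}. The only special subvariety containing $A$ is $\ca A_g$, and $\operatorname{PGSp}_{2g}$ is simple. So the image of $B$ is either a point or $\ca A_g$.

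In the second case $B$ is a torsion translate of a proper abelian subscheme, by Theorem \ref{thm:bialg}. The geometric generic abelian variety has endomorphism ring $\bb Z$, so some non-trivial relation $\sum a_lx_l=0$ with integer coefficients holds for all points $(x_1,\dots,x_r)$ of $B$. This contradicts the independence of the $\gamma_l$.
\end{proof}

\section{Cycles supported on a subgroup of small rank}\label{sec:rank}

In this section we prove Theorem \ref{thm:intro_rank}. It costs nothing to treat cycles on $A^s$, and we will use this extra generality in Section \ref{sec:divisors}.

\begin{theorem}\label{thm:tensor}
Let $A$ be Hodge generic of dimension $g$, let $1\le s\le g$, and let
\[
Z=\sum_j n_j[(x_{j1},\dots,x_{js})]
\]
be a zero-cycle which vanishes in $\CH_0(A^s)_{\bb Q}$. Suppose that the $x_{ji}$ generate a subgroup of rank $r$, with $rs\le\mu_s(A)$. Then
\begin{equation}\label{eq:tensor}
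\sum_j n_j\,x_{j1}\otimes\dots\otimes x_{js}=0\quad\text{in }V^{\otimes s}.
\end{equation}
\end{theorem}

Theorem \ref{thm:intro_rank} follows by pushing forward along the diagonal $A\to A^s$.

\subsection{Spreading out}\label{sec:spread}

We may assume $r\ge1$. After pushing forward along an isogeny we may also assume that $A$ is principally polarised, and we choose a level $3$ structure. Write $m=m(A)$. Choose points $\gamma_1,\dots,\gamma_r$ among the $x_{ji}$ which are linearly independent in $V$, and write
\begin{equation}\label{eq:coords}
x_{ji}=\sum_{l=1}^r a_{jil}\gamma_l\quad\text{in }V,\qquad a_{jil}\in\bb Q.
\end{equation}
Since $Z$ is rationally trivial there are smooth projective curves $C_\alpha$, maps $f_\alpha\colon C_\alpha\to A^s$, non-constant functions $\varphi_\alpha$ on $C_\alpha$, and rational numbers $q_\alpha$, finite in number, with
\begin{equation}\label{eq:rat}
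Z=\sum_\alpha q_\alpha f_{\alpha*}\operatorname{div}\varphi_\alpha.
\end{equation}

All these objects, including the individual zeros and poles of the $\varphi_\alpha$, are defined over a subfield of $\bb C$ finitely generated over $\overline{\bb Q}$. We spread them out over a smooth irreducible $\overline{\bb Q}$-variety $S_0$ with this function field; the original objects are the fibres over a point $o\in S_0(\bb C)$. Shrinking $S_0$ we may assume that:
\begin{enumerate}
\item the $C_\alpha$ extend to smooth proper families and the $\varphi_\alpha$ to finite maps, whose divisors are supported on disjoint sections;
\item the identity \eqref{eq:rat} holds between formal sums of sections, and a non-zero integer multiple of \eqref{eq:coords} holds in the group of sections;
\item the classifying map $S_0\to\ca A_g$ has constant rank.
\end{enumerate}
This rank is the transcendence degree of the moduli point of $A$, which is $m$. We can therefore choose a smooth irreducible locally closed subvariety $S\subseteq S_{0,\bb C}$ of dimension $m$, passing through $o$, such that $S\to\ca A_g$ is unramified. The sections $\gamma_l$ lift this map to a map $S\to M$.

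\subsection{The first rows of the period matrix}

On a small connected neighbourhood $\Omega$ of $o$ in $S(\bb C)$, lift $S\to M$ to a holomorphic map $(\tau,z)\colon\Omega\to\ca D$. Since $\tau$ is symmetric, its first $s$ rows have $gs-\binom s2$ free entries. Together with the first $s$ rows of $z$ they define a map
\begin{equation}
\Phi=\big((\tau_{ih})_{i\le s,\ i\le h\le g},\ (z_{il})_{i\le s,\ l\le r}\big)\colon\Omega\longrightarrow\bb C^e,\qquad e=gs-\binom s2+rs.
\end{equation}
The hypothesis $rs\le\mu_s(A)$ says exactly that $e\le m$.

\begin{proposition}\label{prop:submersion}
The map $\Phi$ is a submersion at some point of $\Omega$.
\end{proposition}

\begin{proof}
Suppose not. Then every component of every fibre of $\Phi$ has dimension greater than $m-e$. Let $U_0$ be such a component passing through $o$. It has positive dimension, as $m\ge e$.

Let $X$ be the closure of the image of $S$ in $M$, so that $\dim X=m$. Let $L\subseteq\ca D$ be the locus on which the $e$ coordinates appearing in $\Phi$ take the same values as at $o$. The map $(\tau,z)$ is an immersion, and it sends $U_0$ into an irreducible component $U$ of $L\cap u^{-1}(X)$. Hence $\dim U>\dim X-e$.

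By Theorem \ref{thm:AS} the set $u(U)$ lies in a bi-algebraic subvariety $B\ne M$. This subvariety contains $(A,\gamma_1,\dots,\gamma_r)$, so by Lemma \ref{lem:vertical} it maps to a point of $\ca A_g$. Thus $U_0$ is contracted by the unramified map $S\to\ca A_g$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tensor}}

Choose a point as in Proposition \ref{prop:submersion}, and let $Y\subseteq\Omega$ be a small connected piece, through that point, of the locus on which the first $s$ rows of $\tau$ are constant. Then $Y$ is a complex manifold, and the $rs$ forms
\begin{equation}\label{eq:dz}
dz_{il}\qquad(1\le i\le s,\ 1\le l\le r)
\end{equation}
are linearly independent at every point of $Y$.

The family $A_Y$ of abelian varieties over $Y$ is the quotient of $Y\times\bb C^g$ by the maps
\[
(y,\zeta)\longmapsto(y,\ \zeta+b+\tau(y)c),\qquad b,c\in\bb Z^g.
\]
For $i\le s$ each of these maps changes the coordinate $\zeta_i$ by a constant. So $d\zeta_i$ descends to a holomorphic $1$-form on the total space $A_Y$. On the $s$-fold fibre power of $A_Y$ over $Y$ we obtain the holomorphic $s$-form
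\[
\eta=\operatorname{pr}_1^*d\zeta_1\wedge\dots\wedge\operatorname{pr}_s^*d\zeta_s.
\]
Applying Lemma \ref{lem:mumford} to each $f_\alpha^*\eta$ and using \eqref{eq:rat}, we find
\begin{equation}\label{eq:forms}
\sum_j n_j\,x_{j1}^*d\zeta_1\wedge\dots\wedge x_{js}^*d\zeta_s=0\quad\text{on }Y.
\end{equation}

Write $z_l$ for the $l$th column of $z$. By \eqref{eq:coords}, a lift of the section $x_{ji}$ to $\bb C^g$ has the form $\sum_la_{jil}z_l+b+\tau c$ with constant vectors $b,c\in\bb Q^g$. The $i$th coordinate of $b+\tau c$ is constant on $Y$, so
\[
x_{ji}^*d\zeta_i=\sum_la_{jil}\,dz_{il}.
\]
Since the forms \eqref{eq:dz} are independent, so are the $r^s$ products $dz_{1l_1}\wedge\dots\wedge dz_{sl_s}$. Comparing their coefficients in \eqref{eq:forms} gives
\[
\sum_jn_j\,a_{j1l_1}\cdots a_{jsl_s}=0\qquad\text{for all }l_1,\dots,l_s.
\]
The left side is the coefficient of $\gamma_{l_1}\otimes\dots\otimes\gamma_{l_s}$ in \eqref{eq:tensor}. \qed

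\subsection{Torsion points}

\begin{proof}[Proof of Corollary \ref{cor:intro_torsion}]
In both parts the `if' direction follows from Theorem \ref{thm:bloch}.

(1) The cycle $([x]-[0])^{*k}$ is supported on a subgroup of rank at most $1$, and by \eqref{eq:exp} its $k$th power sum is $k!\,x^k$. As $k\le\mu_k(A)$, Theorem \ref{thm:intro_rank} gives $x=0$ in $V$. If $g\ge k+\sqrt{2k}$ then $\binom{g-k+1}{2}\ge(g-k)^2/2\ge k$.

(2) The Albanese map shows that $\sum x_i=0$, so the $x_i$ generate a subgroup of rank $r\le k-1$. Then $2r\le\binom{g-1}{2}=\mu_2(A)$, and Theorem \ref{thm:intro_rank} gives $\sum x_i^2=0$. For every linear form $\lambda\colon V\to\bb Q$ we obtain $\sum\lambda(x_i)^2=0$. Hence all the $x_i$ vanish in $V$.
\end{proof}

\section{Cycles with small support}\label{sec:support}

We now replace the bound on the rank by a bound on the number of points, and apply the result to effective cycles.

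\subsection{From power sums to rank}

\begin{lemma}\label{lem:castelnuovo}
Let $E$ be a set of $N\ge1$ points in a $\bb Q$-vector space, whose affine span has dimension $r$. Suppose there are non-zero rational numbers $(n_x)_{x\in E}$ such that $\sum n_xf(x)=0$ for every polynomial function $f$ of degree at most $d$. Then
\[
N\ge\lceil d/2\rceil(r+1).
\]
\end{lemma}

\begin{proof}
We work in the affine span of $E$. Define $B_1,B_2,\dots$ by letting $B_j$ be a maximal affinely independent subset of $E\setminus(B_1\cup\dots\cup B_{j-1})$. It suffices to show that $B_j$ spans whenever $2j-1\le d$.

Suppose that $j$ is the first index for which this fails, and choose $x\in E$ outside the affine span of $B_j$. There is a function $f_j$ of degree at most $1$ which vanishes on $B_j$ but not at $x$. By maximality of $B_j$ it vanishes on all of $E\setminus(B_1\cup\dots\cup B_{j-1})$.

For $i<j$ the set $B_i$ is an affine basis; let $(\lambda_b)_{b\in B_i}$ be its barycentric coordinates. If $x\in B_i$ put $f_i=\lambda_x$. Otherwise there are two different elements $b,b'\in B_i$ with $\lambda_b(x)\lambda_{b'}(x)\ne0$, and we put $f_i=\lambda_b\lambda_{b'}$. In both cases $f_i$ has degree at most $2$, vanishes on $B_i\setminus\{x\}$, and does not vanish at $x$.

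The product $f=f_1\cdots f_j$ has degree at most $2j-1\le d$, and vanishes at every point of $E$ except $x$. The hypothesis then gives $n_x=0$, a contradiction.
\end{proof}

\subsection{The induction}

\begin{theorem}\label{thm:sums}
Let $A$ be Hodge generic of dimension $g$, and let $Z$ be a zero-cycle which vanishes in $\CH_0(A)_{\bb Q}$ and is such that $\overline Z$ is supported at no more than $N$ points. If $1\le s\le g$ and $3N\le\mu_s(A)$, then $p_t(Z)=0$ for $0\le t\le s$.
\end{theorem}

\begin{proof}
Both the hypothesis and the conclusion depend only on $\overline Z$, and are invariant under translation. We may therefore assume that $Z\ne0$, that the points of its support have distinct images in $V$, and that one of them is $0$. The rank $r$ of the group generated by the support is then the dimension of its affine span in $V$.

The degree and the Albanese map give $p_0(Z)=0$ and $p_1(Z)=0$. Let $2\le t\le s$, and suppose that $p_0(Z),\dots,p_{t-1}(Z)$ vanish. Lemma \ref{lem:castelnuovo} with $d=t-1$ gives $\lfloor t/2\rfloor(r+1)\le N$. Now $t\le3\lfloor t/2\rfloor$, and $\mu_t(A)$ is decreasing in $t$ for $t\le g$, so
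\[
rt\le3N\le\mu_s(A)\le\mu_t(A).
\]
By Theorem \ref{thm:intro_rank} we have $p_t(Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_sums}]
The case $t=0$ is clear. If $1\le t\le g-\sqrt{6N}$ then $\mu_t(A)\ge(g-t)^2/2\ge3N$, and Theorem \ref{thm:sums} applies.
\end{proof}

\begin{corollary}\label{cor:support}
Let $A$ be very general of dimension $g$. Let $\nu(A)$ be the least number of points in the support of a zero-cycle $Z$ with $\overline Z\ne0$ which vanishes in $\CH_0(A)_{\bb Q}$. Then
\[
g+1-\sqrt{6g}<\nu(A)\le g+2.
\]
\end{corollary}

\begin{proof}
For the upper bound take $([x]-[0])^{*(g+1)}$ with $x$ of infinite order. For the lower bound we may assume that $N=\nu(A)$ is at most $g$. One of $N$ points of $V$ can be separated from the others by a polynomial of degree $N-1$, so $p_t(Z)\ne0$ for some $t\le N-1$. Theorem \ref{thm:intro_sums} then gives $N-1>g-\sqrt{6N}\ge g-\sqrt{6g}$.
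\end{proof}

\subsection{The Prouhet--Tarry--Escott problem}

\begin{lemma}\label{lem:PTE}
Let $A$ be very general of dimension $g$. If $1\le s\le g$ and $6\kappa(A)\le\binom{g-s+1}{2}$, then $P(s)\le\kappa(A)$.
\end{lemma}

\begin{proof}
Put $k=\kappa(A)$, and let $\sum[x_i]$ and $\sum[y_i]$ be rationally equivalent cycles of degree $k$ with different images in $V$. Theorem \ref{thm:sums}, applied to their difference with $N=2k$, gives $\sum x_i^t=\sum y_i^t$ for $t\le s$. Choose a linear form $\lambda\colon V\to\bb Q$ which is injective and integer-valued on the finite set of images of the $x_i$ and $y_i$. Then $(\lambda(x_i))_i$ and $(\lambda(y_i))_i$ are different multisets of $k$ integers with the same power sums up to degree $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_PTE}]
Let $(a_i)$ and $(b_i)$ be different multisets of $P(g)$ integers with the same power sums up to degree $g$, and let $x\in A$ have infinite order. The cycles $\sum[a_ix]$ and $\sum[b_ix]$ have different images in $V$, and are rationally equivalent by Theorem \ref{thm:bloch}. So $\kappa(A)\le P(g)$.

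Now put $s=\lfloor g/4\rfloor\ge1$, and suppose that $\kappa(A)<P(s)$. By \eqref{eq:PTE} we have
\[
6\kappa(A)\le3s(s+1)\le\binom{3s+1}{2}\le\binom{g-s+1}{2}.
\]
Lemma \ref{lem:PTE} then gives $P(s)\le\kappa(A)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro_orbits}]
The `if' direction is Theorem \ref{thm:bloch}, and equivalent cycles have the same sum in $A$. It remains to show that $\kappa(A)>g-\sqrt{12g}$. If not, put $s=\kappa(A)$. Then $\binom{g-s+1}{2}\ge(g-s)^2/2\ge6g\ge6\kappa(A)$. So Lemma \ref{lem:PTE} gives $P(s)\le s$, contrary to \eqref{eq:PTE}.
\end{proof}

\subsection{Examples}\label{sec:examples}

\subsubsection{Long relations}
Some bound on $N$ is needed in Theorem \ref{thm:sums}, even for $s=2$. Let $C\to A$ be a non-constant map from a smooth projective curve, and let $Z_c$ be the images in $A$ of the fibres of a finite map $C\to\bb P^1$. These cycles are all rationally equivalent. If $p_2(Z_c)=p_2(Z_0)$ then any linear form on $V$ vanishing on the support of $Z_0$ also vanishes on that of $Z_c$, since a sum of squares of rational numbers is zero only if each term is. So $Z_c$ is supported in a fixed countable subgroup of $A(\bb C)$. Hence $p_2(Z_c)\ne p_2(Z_0)$ for all but countably many $c$.

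\subsubsection{Kummer varieties}
Suppose that $\mu_2(A)\ge4$ and that $A$ is Hodge generic. This holds if $A$ is very general with $g\ge5$, and if $A$ is the jacobian of a very general curve of genus $g\ge6$. If $[x]+[-x]$ is rationally equivalent to $[y]+[-y]$, then Theorem \ref{thm:intro_rank} gives $x^2=y^2$ in $\Sym^2V$. So one of $x-y$ and $x+y$ is torsion.

\subsubsection{Plane quartics}
Let $C$ be a very general plane quartic, so that its jacobian $A$ is a very general abelian threefold. Let $p$ be a flex, and project from the other point at which the tangent line at $p$ meets $C$. This gives a map of degree $3$ having $3p$ as a fibre. Triple covers of genus $3$ with only total ramification have two moduli, so our map also has a fibre $2q+q'$ with $q\ne p$.

Embed $C$ in $A$ using $p$ as origin, and put $x=q-p$. Then $q'-p=-2x$, and in $\CH_0(A)$ we have
\[
0=2[x]+[-2x]-3[0]=[-2x]*(2[x]+[0])*([x]-[0])^{*2}.
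\]
The first two factors have non-zero degree, so are units in $\CH_0(A)_{\bb Q}$ by Theorem \ref{thm:bloch}. Hence $([x]-[0])^{*2}=0$ in $\CH_0(A)_{\bb Q}$. But $x$ is not torsion: a map from $C$ to $\bb P^1$ totally ramified at both $p$ and $q$ would have at most $8$ branch points, and curves admitting such a map have at most $5$ moduli. Here $r=1$, $s=2$ and $\mu_2(A)=1$. So the inequality in Theorem \ref{thm:intro_rank} cannot be relaxed to $rs\le\mu_s(A)+1$.

\section{Products of algebraically trivial divisors}\label{sec:divisors}

We end by translating the results of Section \ref{sec:rank} into statements about divisors.

\begin{theorem}
Let $A$ be Hodge generic of dimension $g$, and let $D_1,\dots,D_r\in\Pic^0(A)$ be linearly independent over $\bb Z$. If $1\le s\le g$ and $rs\le\mu_s(A)$, then the monomials of degree $s$ in the $D_l$ are linearly independent in $\CH^s(A)_{\bb Q}$.
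\end{theorem}

\begin{proof}
We view the $D_l$ as points of the dual abelian variety $\hat A$, which is isogenous to $A$. The Fourier transform $\CH_0(\hat A)_{\bb Q}\to\CH^*(A)_{\bb Q}$ is injective and sends $[D]$ to $\exp(D)$; see \cite{Bea}. For a homogeneous polynomial $F$ of degree $s$ with rational coefficients, consider the zero-cycle
\[
Z=F(\log[D_1],\dots,\log[D_r])
\]
formed with the Pontryagin product. Its Fourier transform is $F(D_1,\dots,D_r)\in\CH^s(A)_{\bb Q}$. If this vanishes then $p_s(Z)=0$ by Theorem \ref{thm:intro_rank}. On the other hand, by \eqref{eq:exp} the power sum $p_s(Z)$ is $s!$ times the element $F(D_1,\dots,D_r)$ of $\Sym^s(\hat A(\bb C)\otimes\bb Q)$. Hence $F=0$.
\end{proof}

\begin{theorem}
Let $C$ be a very general curve of genus $g$, and let $D$ and $D'$ be divisors of degree zero on $C$ whose classes have infinite order.
\begin{enumerate}
\item If $g\ge4$ then $D\times D\ne0$ in $\CH_0(C\times C)_{\bb Q}$.
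\item If $g\ge6$ then $D\times D'\ne0$ in $\CH_0(C\times C)_{\bb Q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The jacobian $A$ of $C$ is Hodge generic with $m(A)=3g-3$, so $\mu_2(A)=g-2$. Let $x,x'\in A$ be the classes of $D$ and $D'$, where we take $D'=D$ in case (1), and let $\iota\colon C\to A$ be an Abel--Jacobi map.

Under \eqref{eq:exp}, pushing forward along multiplication by $n$ acts on $\Sym^tV$ as $n^t$. So some rational combination $\pi$ of these operators acts as the projection onto $\Sym^1V$. By Theorem \ref{thm:bloch} we have $\pi\iota_*D=\log[x]$ and $\pi\iota_*D'=\log[x']$ in $\CH_0(A)_{\bb Q}$.

If $D\times D'=0$ it follows that $\log[x]\times\log[x']=0$ in $\CH_0(A^2)_{\bb Q}$. The coordinates of the points of this cycle generate a group of rank $1$ in case (1), and of rank at most $2$ in case (2). So Theorem \ref{thm:tensor} applies with $s=2$, and gives $x\otimes x'=0$ in $V\otimes V$. This is impossible, as $x$ and $x'$ have infinite order.
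\end{proof}

\end{document}
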